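\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\co}{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ep}{\epsilon}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{section} \numberwithin{prop}{section}
\title[Nodal curves and Seiberg--Witten invariants]{Nodal curves and Seiberg--Witten invariants of symplectic 4-manifolds}
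\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the primary Gromov--Witten invariants of a closed symplectic 4-manifold, in all genera and all homology classes, are determined by its Seiberg--Witten invariants. When $b^+>1$ we give a closed formula for them, as a sum over sequences of basic classes. The proof uses a Lefschetz pencil to replace the almost complex structure by integrable structures which depend on the curve being counted. Pardon's correspondence between stable maps and stable pairs can then be applied.
\end{abstract}
\maketitle

\section{Introduction}

Throughout this paper $(X,\omega)$ is a closed connected symplectic 4-manifold with canonical class $K$. We identify $H_2(X;\Z)$ with $H^2(X;\Z)$ and put $d(A)=\frac12(A^2-K\cdot A)$. Taubes \cite{Taubes} proved that the Seiberg--Witten invariants of $X$ count embedded pseudoholomorphic curves. Ionel and Parker \cite{IP} matched his count with those Gromov--Witten invariants of \cite{RT} whose genus is the one given by the adjunction formula. The remaining Gromov--Witten invariants count curves with some number $n>0$ of nodes, which move in families of complex dimension $d(A)-n$. One would like to know whether they contain anything that the Seiberg--Witten invariants do not.

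The main obstacle is explained by Usher in \cite{Usher}. Once $n>0$, curves of almost any kind can occur with multiplicity in the limit of a family of nodal curves, and the multiple covers may form a larger space than the curves one means to count. Usher constructs a substitute invariant from the relative Hilbert schemes of Donaldson and Smith \cite{DS}, compares it with a nodal curve count in classes where multiple covers are excluded, and proves a vanishing theorem for it when $b^+$ is large. He also proposes a link with the family Seiberg--Witten invariants, which had led Liu \cite{Liu} to expect that counts of singular curves vanish when $b^+>1$. For K\"ahler surfaces with a smooth canonical curve the Gromov--Witten invariants are known, by Lee and Parker \cite{LP} and Gunningham \cite{Gun}, and they are often nonzero for $n>0$. That calculation depends on a holomorphic 2-form. We will treat all symplectic 4-manifolds and all classes.

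Let $\bA=\Q[U]\otimes\Lambda^*H_1(X;\Q)$, where $U$ has degree 2 and $H_1$ has degree 1. The \emph{constraints} of a monomial $x=U^a\gamma_1\cdots\gamma_b$ are $a$ points and $b$ loops representing the $\gamma_i$. For $A\ne0$ let $GW_A(x)$ be the Gromov--Witten invariant counting connected curves in class $A$ which meet these constraints. The Euler characteristic $\chi$ of the domain is fixed by
\begin{equation}\label{index}
-\chi=2K\cdot A+\deg x .
\end{equation}
By the divisor and fundamental class axioms, these numbers give all primary invariants of $X$ in nonzero classes; the invariants $RT_n(A)$ of \cite{Usher} are the $GW_A(U^{d(A)-n})$. We write $GW^\bullet_A(x)$ for the count of possibly disconnected curves with no contracted connected component. The two kinds of invariant determine each other by the usual exponential formula.

Let $SW_A\co\bA\to\Q$ be the Seiberg--Witten invariant of the canonical spin$^c$ structure twisted by $A$. It vanishes outside degree $2d(A)$. We use Taubes' chamber if $b^+=1$, and normalize so that $SW_0(1)=1$.

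\begin{thm}\label{main}
Let $X_1$ and $X_2$ be closed symplectic 4-manifolds. Suppose that an orientation-preserving ring isomorphism $H^*(X_1;\Z)\to H^*(X_2;\Z)$ identifies their canonical classes and their Seiberg--Witten invariants. Then it identifies all of their invariants $GW_A(x)$.
\end{thm}

The proof gives a universal formula, Theorem \ref{formula}. Since the Seiberg--Witten invariants are smooth invariants, we obtain:

\begin{cor}
Let $\phi\co X_1\to X_2$ be an orientation-preserving diffeomorphism of closed symplectic 4-manifolds which identifies their canonical spin$^c$ structures. If $b^+=1$, assume that $[\omega_1]\cdot\phi^*[\omega_2]>0$. Then $\phi$ identifies their primary Gromov--Witten invariants in all genera.
\end{cor}

When $b^+>1$ the formula can be evaluated completely.

\begin{thm}\label{closed}
Suppose that $b^+(X)>1$. Then $GW_A(x)=0$ whenever $\deg x>0$, and
\begin{multline}\label{closedform}
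\exp\Big(\sum_{A\neq0}GW_A(1)\,T^A\Big)\\
=\sum_{(A_1,A_2,\ldots)}\ \prod_{m\geq1}SW_{A_m}(1)\left(\frac{(m!)^2}{2^{m-1}}\right)^{A_m^2}T^{mA_m}\prod_{m<m'}\left(\frac{m'+m}{m'-m}\right)^{2A_m\cdot A_{m'}} .
\end{multline}
The sum is over sequences in $H^2(X;\Z)$ with finitely many nonzero terms.
\end{thm}

For example, suppose that the only classes with $SW_A\ne0$ are $0$ and $K\neq 0$, and put $\sigma=SW_K(1)$. Then the right side is
\[ 1+\sigma T^K+\sigma 2^{K^2}T^{2K}+\big(\sigma 9^{K^2}+18^{K^2}\big)T^{3K}+\cdots , \]
which is the series of spin Hurwitz numbers found in \cite{LP,Gun} for surfaces of general type. Those results are not used in the proof.

The argument runs as follows. In Section \ref{charts} we use a Lefschetz fibration to turn the count of pseudoholomorphic curves in $X$ into a count of holomorphic curves in a family of noncompact complex surfaces. The canonical bundles of these surfaces are Calabi--Yau threefolds, and a theorem of Pardon \cite{Pardon} converts their Gromov--Witten invariants into stable pair invariants. In Section \ref{pairs} we express the latter through counts of divisors. Multiple covers are accounted for at this stage: $A_m$ is the class of a divisor which is thickened to order $m$ in the fiber direction. Section \ref{series} computes the constants in (\ref{closedform}) from a formula of Giacchetto, Kramer, Lewa\'nski and Sauvaget \cite{GKLS} for an exceptional curve. After reviewing Taubes' results in Section \ref{review}, we show in Section \ref{proofs} that the divisor counts are the Seiberg--Witten invariants, and deduce the theorems. Section \ref{tech} contains two technical arguments.

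Several ideas are borrowed. Letting the complex structure depend on the configuration is the idea behind the structures compatible with the strata in \cite{DS}, Voisin's almost complex Hilbert schemes \cite{Voisin}, and the graph trick of \cite{Pardon}. For projective surfaces, the relation between sheaf counting, nested Hilbert schemes and Seiberg--Witten invariants was developed in \cite{Kool,KT,GSY,GT,Laa}, and Section \ref{pairs} adapts that work to noncompact families. Oberdieck and Pandharipande \cite{OP} have applied Pardon's theorem to the Gromov--Witten theory of K3 and abelian surfaces.

We end the introduction with two comments on scope. First, we use Pardon's theorem in the complex analytic generality in which it is stated. As his Remark 1.8 notes, this presumes the analytic versions of the usual moduli spaces and obstruction theories, and we adopt the same foundations. Second, we do not treat descendants or classes from $\overline{\mathcal M}_{g,n}$, and we make no claim about the conjecture of \cite{Usher} concerning the auxiliary invariant $\mathcal{FDS}$.

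\section{Complex structures which move with the curve}\label{charts}

\begin{dfn}
Let $\Lambda>0$. We call $X$ \emph{$\Lambda$-admissible} if $[\omega]$ is rational and $X$ is equipped with
\begin{itemize}
\item[(i)] a Lefschetz fibration $f\co X\to S^2$ whose fibers $\Sigma_t$ are irreducible, have at most one node, and have arithmetic genus at least 2 and area greater than $\Lambda$; and
\item[(ii)] a tame almost complex structure $j_0$ which makes $f$ holomorphic and is integrable over a small open neighborhood $V$ of the critical values.
\end{itemize}
\end{dfn}

Admissible manifolds are obtained by blowing up. If $[\omega]$ is integral, then for all large even $k$ there is a Lefschetz pencil on $X$ with irreducible fibers in the class $k[\omega]$ \cite{Don,Smith}. It is holomorphic for a tame structure which is integrable near the critical points and the $k^2[\omega]^2$ base points. This structure lifts to the blowup at the base points, where it is tamed by the blowup forms with sufficiently small exceptional spheres. If $k[\omega]^2>\Lambda$ we get (i). Near a singular fiber, $f$ is smoothly equivalent to a holomorphic smoothing of that fiber, by an equivalence whose derivative can be taken complex linear near the node and along the fiber. Cutting off gives (ii) after a $C^0$-small change.

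In this section $X$ is $\Lambda$-admissible. Fix a closed neighborhood $V_0\subset V$ of the critical values. Let $\mathcal J$ be the space of almost complex structures which make $f$ holomorphic and agree with $j_0$ on the fibers and over $V_0$. If $z$ is a coordinate on the base and $w$ is a fiberwise holomorphic coordinate, such a structure is given by
\begin{equation}\label{b}
T^{0,1}=\langle\partial_{\bar z}+b(z,w)\partial_w,\ \partial_{\bar w}\rangle ,
\end{equation}
and it is integrable exactly when $\partial_{\bar w}b=0$ \cite[Section 2]{Usher1}. Thus $\mathcal J$ is a complex affine space, and integrable structures can be patched by a partition of unity on the base. This is our reason for using the fibration. After perturbing $j_0$ outside $f^{-1}(V)$, we assume that all simple $j_0$-curves other than fibers are regular; see the proof of \cite[Lemma 2.1]{Usher1}.

\subsection{Charts}
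An \emph{$\ep$-cycle} is a sum of irreducible curves with positive multiplicities and total area at most $\Lambda$, each curve being holomorphic for some $j\in\mathcal J$ with $\|j-j_0\|_{C^0}<\ep$. We always take $\ep$ so small that these structures are uniformly tame. Then no component is a fiber, only finitely many homology classes occur, and the genera of the components are bounded by adjunction. Gromov compactness holds for $C^0$-convergent almost complex structures \cite{IS}. So as $\ep\to0$, every $\ep$-cycle is close in the Hausdorff metric to a $j_0$-cycle in the same class.

An $\ep$-cycle $C$ in class $A$ defines a continuous map $t\mapsto C_t=C\cap\Sigma_t$ from $S^2$ to $\Sym^rX$, where $r=A\cdot[\Sigma_t]$. Let $\cK_A$ be the uniform closure of the set of these maps.

\begin{lemma}
For small $\ep$, the space $\cK_A$ is compact.
\end{lemma}
\begin{proof}
Given a $j_0$-cycle $C$ and $t\in S^2$, choose a closed disc $\Delta$ around $t$ and disjoint coordinate neighborhoods $O_i$ of the points of $C_t$ which cover $C\cap f^{-1}(\Delta)$. They also cover $C'\cap f^{-1}(\Delta)$ for all $C'$ close to $C$. By compactness of the space of $j_0$-cycles, finitely many such choices serve for all $\ep$-cycles.

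Let $g$ be a monomial in the fiber coordinate of $O_i$, or in its two holomorphic coordinates if $O_i$ is centered at a critical point. Then $\bar\partial_jg$ is a uniformly bounded multiple of $d\bar z$. The sum of the values of $g$ over $C'_t\cap O_i$ is a bounded continuous function of $t$, whose $\bar\partial$-derivative is uniformly bounded away from finitely many points, and so also as a distribution. These functions are therefore uniformly H\"older on smaller discs. They determine $C'_t$, and the Arzel\`a--Ascoli theorem applies.
\end{proof}

A \emph{holomorphic family} over a complex manifold $B$ will mean an open set $\cS\subset B\times X$, together with smoothly varying structures $j_y$ on its slices $\cS_y$. We require that they equal $j_0$ over $V_0$, lie within $\ep$ of $j_0$, and have the form (\ref{b}) with $b$ holomorphic in $(y,w)$. Then $\cS$ is a complex manifold and $\pi\co\cS\to B$ is a holomorphic submersion. By cutting off $j_y-j_0$, we see that compact holomorphic cycles in $\cS_y$ of area at most $\Lambda$ are $\ep$-cycles.

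Let $Q$ be a closed subset of $\cK_{A_1}\times\cdots\times\cK_{A_N}\times\Sym^nX$. For $\xi\in Q$, let $|\xi|\subset X$ be the union of the supports of its entries.

\begin{dfn}
A \emph{chart} for $Q$ is a holomorphic family $\cS$ over some $B=\C^\nu$, with a continuous map $\rho\co Q\to B$ such that $|\xi|\subset\cS_{\rho(\xi)}$ for all $\xi\in Q$.
\end{dfn}

\begin{prop}
Every such $Q$ has a chart.
\end{prop}
\begin{proof}
Let $t\notin V$. Embed the compact space $\prod_m\Sym^{r_m}\Sigma_t\times\Sym^nX$ topologically in some $\R^{\nu_t}$, and let $\rho_t\co Q\to\R^{\nu_t}$ be the resulting map. The set
\[ G=\{(\rho_t(\xi),p):\xi\in Q,\ p\in|\xi|\cap\Sigma_t\} \]
is compact and has finite fibers over $\R^{\nu_t}$. By Lemma \ref{local}, it lies in a holomorphic family $(\cS^t,j^t)$ over $\C^{\nu_t}$. Since $Q$ is compact, $t$ has a neighborhood $\Delta_t$ such that $(\rho_t(\xi),p)\in\cS^t$ whenever $p\in|\xi|\cap f^{-1}(\Delta_t)$. For $t\in V$ take $\nu_t=0$, $\Delta_t=V$, $\cS^t=f^{-1}(V)$ and $j^t=j_0$.

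Choose a finite partition of unity $\{\eta_t\}$ on $S^2$ subordinate to the $\Delta_t$, and put $\rho=(\rho_t)$. Let $\cS$ be the set of $(y,p)$ such that $(y_t,p)\in\cS^t$ whenever $f(p)$ lies in the support of $\eta_t$. This is open, and $j_y=\sum(\eta_t\circ f)\,j^t_{y_t}$ makes it a holomorphic family.
\end{proof}

\subsection{Counting divisors}
We use the virtual classes of \cite{BF}, in rational Borel--Moore homology. They are compatible with products and with change of the smooth base $B$. Two further properties are given in Lemma \ref{virtual}.

Let $\cZ_A$ be the relative Douady space of compact effective divisors of class $A$ in the fibers of a holomorphic family, and let $D$ be the universal divisor. By Weierstrass preparation, $\cZ_A$ is homeomorphic to the space of such cycles. It has a relative perfect obstruction theory with tangent complex $R\pi_*\cO_D(D)$, as in \cite{DKO}. The line bundle $\cO(D)$ is trivialized away from $D$, so it extends topologically to $X\times\cZ_A$. Write its first Chern class as
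\[ \ell=A+\sum_a\gamma^a\otimes\gamma_a+U , \]
where $\gamma^a$ and $\gamma_a$ are dual bases of $H^1(X;\Q)$ and $H_1(X;\Q)$. This defines a homomorphism $\bA\to H^*(\cZ_A)$, under which a monomial is supported on the divisors meeting its constraints. The divisor $D$ is finite over $\cZ_A\times S^2$, so it is a projective family of local complete intersection curves. The Riemann--Roch theorem for such families \cite{FM} gives
\begin{equation}\label{grr}
\ch R\pi_*(\cO_D\otimes M)=\int_X\ch(M)(1-e^{-\ell})\operatorname{td}(X)
\end{equation}
for any holomorphic line bundle $M$ which extends topologically over $X$ in the same way.

Given a chart for $\cK_A$, let $\theta$ be the pullback of the Thom class of $\C^\nu$ under the map $(y,C)\mapsto y-\rho(C)$ on $\cZ_A$. The zero set of this map is compact. Indeed, a sequence of zeros has a subsequence converging in $\cK_A$, the curves stay in a compact subset of $\cS$, and their limit is holomorphic by Bishop's theorem. We may therefore define
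\[ \cD_A(x)=\int_{[\cZ_A]^\vir}\theta\,x\qquad(x\in\bA). \]
In the same way, a chart for $Q$ gives a compactly supported class $\theta$ on any moduli space which maps properly to the space of pairs $(y,\xi)$ with $\xi\in Q$ holomorphic in $\cS_y$.

\begin{lemma}\label{indep}
\emph{(i)} Suppose that such a moduli space, its obstruction theory and a cohomology class $\alpha$ on it are defined for all holomorphic families, compatibly with base change and with shrinking $\cS$. Then the virtual integral of $\theta\alpha$ is independent of the chart.

\emph{(ii)} Put $\cZ_{A_\bullet}=\cZ_{A_1}\times_B\cdots\times_B\cZ_{A_N}$, and let $\cS^n$ be the fiber power of $\cS$ over $B$. For a chart for $\prod\cK_{A_m}\times\Sym^nX$, and for $x_m\in\bA$ and $\alpha\in H^*(X^n)$, we have
\[ \int_{[\cZ_{A_\bullet}\times_B\cS^n]^\vir}\theta\,x_1\cdots x_N\,\alpha=\prod_m\cD_{A_m}(x_m)\cdot\int_{X^n}\alpha . \]
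\end{lemma}
\begin{proof}
Given two charts, consider the structures $(1-\tau)j_y+\tau j'_{y'}$ on $\cS_y\cap\cS'_{y'}$, restricted to where they are within $\ep$ of $j_0$. They form a holomorphic family with parameters $(y,y',\tau)$. The conditions $y=\rho(\xi)$, $y'=\rho'(\xi)$ and $\tau\in[0,1]$ cut out a compact subset of the moduli space. Hence the integrals at $\tau=0$ and $\tau=1$ agree. At $\tau=0$ the structure does not depend on $y'$, and the equation $y'=\rho'(\xi)$ simply eliminates that variable. So we recover the integral for the first chart, and at $\tau=1$ that for the second. This proves (i).

For (ii), note that the integral still makes sense if each of the $N+n$ factors has its own holomorphic family over $B$, provided that the slice of this family at $\rho(\xi)$ contains the corresponding entry of $\xi$. We may also let $\rho$ depend on the order of the points. The same interpolation, done in each factor, connects the given chart to a product of charts for the separate factors. The integral is then a product. On a point factor, $y=\rho(p)$ cuts out a copy of $X$.
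\end{proof}

\subsection{Counting maps}
Let $\overline M_\chi$ be the space of stable maps of class $A$ to the fibers of $\cS$, with possibly disconnected domain and no contracted connected component. Here $\chi$ is the Euler characteristic of a smoothing of the domain. Classes on $\cZ_A$ pull back to $\overline M_\chi$, and $x\in\bA$ pulls back to the usual primary insertion.

\begin{prop}\label{gw}
Let $\omega\cdot A\le\Lambda$, let $x$ be a monomial of even degree, and choose generic constraints for $x$. For all sufficiently small $\ep$, and any chart for $\cK_A$, the following hold.
\begin{itemize}
\item[(i)] If $-\chi<2K\cdot A+\deg x$, the support of $\theta x$ in $\overline M_\chi$ is empty.
\item[(ii)] If equality holds, then near this support $\overline M_\chi$ is a disjoint union of quotients of complex spaces by finite groups, and $\int_{[\overline M_\chi]^\vir}\theta x=GW_A^\bullet(x)$.
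\end{itemize}
\end{prop}
\begin{proof}
For a stable map $\phi$ put $\ind\phi=-\chi/2-K\cdot[\phi]$. Suppose that $\phi$ is $j_0$-holomorphic, meets the constraints, and has image cycle $\sum k_iC_i$. Write $\ind C_i$ for the index of the normalization of $C_i$. By regularity, $\ind C_i\ge0$ and $\sum\ind C_i\geq\frac12\deg x$. By stability and the Riemann--Hurwitz formula,
\[ \ind\phi\geq\sum k_i\ind C_i , \]
with equality only if the domain is smooth and is an unbranched cover of the normalizations. So there is no such $\phi$ in case (i), and (i) follows from Gromov compactness as $\ep\to0$.

In case (ii), these maps form a compact countable set $\mathcal R$. Each $\phi_0\co\Sigma\to X$ in $\mathcal R$ is locally injective. It therefore factors as a topological embedding $\Sigma\to\tilde X$ followed by a local diffeomorphism $\tilde X\to X$, where $\tilde X$ is obtained by gluing small balls along $\Sigma$. The group $\operatorname{Aut}\phi_0$ acts on $\tilde X$. Maps close to $\phi_0$ lift to $\tilde X$, and the lifts are simple because $\Sigma$ is a neighborhood retract. As $\mathcal R$ is totally disconnected, we can cover it by finitely many disjoint open sets of maps, each lying in such a neighborhood of some $\phi_0$.

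By a \emph{solution} we mean a triple $(\tau,y,\phi)$, where $\tau\in[0,1]$, the stable map $\phi$ to $\cS_y$ is holomorphic for $(1-\tau)j_0+\tau j_y$ and meets the constraints, and $y=\rho(\phi)$. The solutions form a compact set. For small $\ep$ they all lie in the chosen open sets. Fix one of these sets and lift to its $\tilde X$; all counts below are to be divided by $|\operatorname{Aut}\phi_0|$.

We may assume that over some small disc in $S^2$ the manifold $\tilde X$ is a disjoint union of coordinate boxes, one for each sheet of $\Sigma$. Add to the coefficient $b$ of (\ref{b}) a term $\sum y_i'b_i$, where $y'_i\in\C$ and each $b_i$ is a bump function of $z$ on one box. This preserves integrability. Such terms give arbitrary normal perturbations of the equation on an open subset of each component. By unique continuation and compactness, finitely many of them make the linearized operator surjective at every solution.

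Near the solutions, the holomorphic maps with parameters $(\tau,y,y')$ thus form an oriented manifold with boundary at $\tau=0,1$. Extend $\rho$ continuously to this manifold. The product of $\theta x$ with the Thom class of $y'$ has compact support, so it has the same integral over the two ends. At $\tau=1$ this is the contribution of our open set to the virtual integral, by base change. At $\tau=0$ the variable $y$ is eliminated, and we get the local degree of the $j_0$-holomorphic curve equation with constraints. This equals the signed count of nearby $J$-curves, for generic tame $J$ close to $j_0$. By \cite{GW} these counts, weighted by automorphisms, add up to $GW^\bullet_A(x)$.
\end{proof}

\section{From stable pairs to divisors}\label{pairs}

We use the following result.

\begin{thm}[{\cite[Theorem 1.7]{Pardon}}]\label{pardon}
Let $Y\to B$ be a holomorphic submersion of complex manifolds with three-dimensional fibers, not necessarily proper. Consider the space of compact effective 1-cycles in the fibers which have Chern number $\kappa$, and all of whose components have nonnegative Chern number. Let $\Theta$ be a compactly supported cohomology class on this space, and put
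\[ PT=\sum_nq^n\int_{[P_n(Y/B)]^\vir}\Theta,\qquad GW=\sum_\chi u^{-\chi}\int_{[\overline M_\chi(Y/B)]^\vir}\Theta , \]
where $P_n$ is the space of stable pairs of Euler characteristic $n$. Then $PT$ is a rational function, and $(-q)^{-\kappa/2}PT=(-iu)^\kappa GW$ when $-q=e^{iu}$.
\end{thm}

In this section $\pi\co\cS\to B$, the class $A$ and a line bundle $L$ on $\cS$ are of one of two kinds.
\begin{itemize}
\item[(a)] $\cS$ is a chart in a $\Lambda$-admissible manifold $X$, $\omega\cdot A\le\Lambda$, and $L=K_{\cS/B}$.
\item[(b)] $B$ is a point, $\cS=X$ is a projective surface, and $L-K$ has nonnegative degree on all components of all divisors in class $A$. We then put $\theta=1$ and define $\cD_A$ as before.
\end{itemize}
The second kind is needed only to compute constants. Let $Y$ be the total space of $L$ and put $\kappa=(L-K)\cdot A$. The circle acts on the fibers of $L$ by the standard character $\ft$. With the equivariant parameter set equal to 1, define
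\[ Z_A(x;q)=\sum_nq^n\int_{[P_n(Y/B)^{S^1}]^\vir}\frac{\theta x}{e(N^\vir)} . \]

\begin{prop}\label{corr}
$Z_A(x;q)$ is rational, and when $-q=e^{iu}$ we have
\[ (-q)^{-\kappa/2}Z_A(x;q)=(-iu)^\kappa\sum_\chi u^{-\chi}N_\chi . \]
In case \emph{(b)}, $N_\chi=\int_{[\overline M_\chi]^\vir}x\cdot c(-R\pi_*\phi^*L)$, where $\phi$ is the universal map and $\pi$ is the projection of its domain. In case \emph{(a)}, for $\ep$ small,
\begin{equation}\label{lead}
Z_A(x;q)=u^{2K\cdot A+\deg x}\big(GW_A^\bullet(x)+O(u)\big).
\end{equation}
\end{prop}
\begin{proof}
The class $\theta x$ does not have compact support on the cycle space of $Y$, so we first cut it down. Let $\lambda$ be the tautological section of $L$ on $Y$. For $a\geq1$ and a smooth 2-form $\eta$ on $\cS$ with values in $L^{-a}$, the function $C\mapsto\int_C\lambda^a\eta$ on cycles in $Y$ is continuous and has weight $a$. If $C$ is not in the zero section then one of these functions is nonzero at $C$, since the power sums of $\lambda$ over the sheets of $C$ do not all vanish.

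The cycles over the support of $\theta$ with $\max|\lambda|=1$ form a compact set. This follows from Bishop's theorem, because $c\,\omega+i\partial\bar\partial|\lambda|^2$ tames the relevant compact parts of the fibers of $Y\to B$ when $c$ is large. Hence finitely many of our functions, $h=(h_1,\ldots,h_M)$, have no common zero over the support of $\theta$ other than the cycles in the zero section. The product $\Theta$ of $\theta x$ with the pullback by $h$ of the equivariant Thom class has compact support. Its restriction to the fixed cycles is $\theta x$ times a nonzero monomial in the equivariant parameter. By repeating some $h_i$ we may assume $M\ge\kappa$.

For large $R$, apply Theorem \ref{pardon} to the family
\[ (Y\times(\C^{R+1}\setminus0))/\C^*\to B\times\PP^R \]
and to $\Theta$ times the power of the hyperplane class which makes the virtual dimension zero. This equates the equivariant integrals of $\Theta$ in the two theories. Localize, and cancel the monomial. The stable pair side is $Z_A(x;q)$. The fixed stable maps are those to the zero section, with virtual normal bundle $R\pi_*\phi^*L\otimes\ft$, and this gives the formula in case (b). In case (a), Proposition \ref{gw}(i) shows that $N_\chi=0$ for $-\chi<2K\cdot A+\deg x$. When equality holds we can localize by Proposition \ref{gw}(ii) and Lemma \ref{virtual}. Only $c_0=1$ contributes, so $N_\chi=GW^\bullet_A(x)$.
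\end{proof}

We now describe the fixed pairs; compare \cite{KT}. The pushforward to $\cS$ of a fixed pair has a weight decomposition
\[ \mathbb F=\bigoplus_{i=0}^{N-1}F_i\otimes(L\ft)^{-i} \]
for some $N$. The section and the module structure give maps $\cO\to F_0\to F_1\to\cdots$, and stability says that each $\cO\to F_i$ is a stable pair on the surface. By \cite[Appendix B]{PT}, families of such pairs are the same as families consisting of a divisor $D_i$ and a zero-dimensional subscheme $W_i\subset D_i$. The derived dual of $\cO\to F_i$ is $E_i=I_i(D_i)$, where $I_i$ is the ideal of $W_i$. Maps $F_{m-1}\to F_m$ respecting the sections are dual to maps $E_m\to E_{m-1}$ respecting the sections. By Hartogs' theorem, such a map is multiplication by the equation $s_m$ of an effective divisor $C_m=D_{m-1}-D_m$. Here $D_N$ and $W_N$ are empty.

Let $A_m=[C_m]$ and let $n_i$ be the length of $W_i$. Then $A=\sum mA_m$, and the Euler characteristic of the pair is
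\begin{equation}\label{euler}
\sum_i\big(\chi(\cO_{D_i}\otimes L^{-i})+n_i\big).
\end{equation}
For fixed $A_\bullet$ and $n_\bullet$, we have identified the fixed locus with the closed subspace $P$ of
\[ H=\cZ_{A_\bullet}\times_B\cS^{[n_0]}\times_B\cdots\times_B\cS^{[n_{N-1}]} \]
on which $s_mI_m\subset I_{m-1}(C_m)$ for $1\le m\le N$. Here $\cS^{[n]}$ is the relative Hilbert scheme of points, which is smooth over $B$.

Write $\pi_!$ for pushforward in $K$-theory. The ideals $I_i$ and the bundles $\cO(C_m)$ are trivialized away from a subset which is proper over the base, so the classes below have proper support. The relative virtual tangent bundle at a pair $(\cO\to F)$ is $\chi(\cO,F)+\chi(F,\cO)-\chi(F,F)$. Resolving $F$ by pullbacks from $\cS$, we find that it equals
\begin{equation}\label{tvir}
\pi_!\big(\mathbb F-\mathbb F^\vee L\ft-\mathbb F^\vee\mathbb F(1-L\ft)\big),\qquad\text{where }F_i=1-E_i^\vee .
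\end{equation}
Its part of weight zero is
\begin{equation}\label{fixed}
\sum_{m=1}^N\pi_!\big(E_{m-1}E_m^\vee-E_{m-1}E_{m-1}^\vee\big)=\sum_{m=1}^N\Big(\pi_!\cO_{C_m}(C_m)+\pi_!(1-I_{m-1}I_{m-1}^\vee)-\mathsf N_m\Big),
\end{equation}
where $\mathsf N_m=\pi_!\big((1-I_{m-1}I_m^\vee)(C_m)\big)$. The class $\mathsf N_m$, which was studied by Carlsson and Okounkov \cite{CO}, has rank $n_{m-1}+n_m$. The other terms on the right make up the relative virtual tangent bundle of $H$.

In case (a), Lemma \ref{indep}(i) allows us to compute the contribution of $P$ with a chart for $\prod\cK_{A_m}\times\Sym^nX$, where $n=\sum n_i$. We do so. Then $\theta$ has compact support on all of $H$. The next lemma is a local version of a theorem of Gholampour and Thomas \cite{GT}.

\begin{lemma}\label{nested}
For every $\alpha\in H^*(H)$,
\[ \int_{[P]^\vir}\theta\alpha=\int_{[H]^\vir}\theta\alpha\prod_mc_{n_{m-1}+n_m}(\mathsf N_m). \]
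The Chern classes of $\mathsf N_m$ above its rank give zero in such integrals over $H$.
\end{lemma}
\begin{proof}
By Lemma \ref{stein} we may assume that $H$ is Stein, and we may shrink it around the support of $\theta$. The universal subschemes $W_m$ and $W_{m-1}$ are finite over $H$, so their union has a Stein neighborhood. There we choose a locally free resolution $0\to G_1\to G_0\to I_m\to0$. Consider the vector bundles
\[ R_a=\pi_*\mathcal Hom(G_a,\cO_{W_{m-1}}(C_m)),\qquad R'=\pi_*\mathcal Ext^1(I_m,\cO(C_m)) \]
on $H$. The cokernel of $R_0\to R_1$ is $\pi_*(\mathcal Ext^1(I_m,\cO(C_m))\otimes\cO_{W_{m-1}})$, a quotient of $R'$. As $H$ is Stein, the quotient map lifts to $R'\to R_1$. Then $R_0\oplus R'\to R_1$ is surjective, and its kernel is a vector bundle with class $\mathsf N_m$.

The composite $G_0\to I_m\xrightarrow{s_m}\cO(C_m)\to\cO_{W_{m-1}}(C_m)$ is a section of $R_0$ which maps to zero in $R_1$. So it is a section of this kernel. It vanishes exactly where $s_mI_m\subset I_{m-1}(C_m)$, also after base change. Thus $P$ is the zero scheme of a section of a bundle with class $\sum\mathsf N_m$, and (\ref{fixed}) allows us to apply Lemma \ref{virtual}(ii).
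\end{proof}

For $x\in\bA$, let $\hat x\in\bA^{\otimes N}$ be its image under $U\mapsto\sum mU_m$ and $\gamma\mapsto\sum m\gamma_m$, where the subscript indicates the tensor factor. This is the pullback of $x$ under $(C_m)\mapsto\sum mC_m$.

\begin{prop}\label{universal}
There is a finite sum formula
\begin{equation}\label{sum}
Z_A(x;q)=\sum_{\sum mA_m=A}(\cD_{A_1}\otimes\cdots\otimes\cD_{A_N})\big(\hat x\,\Psi_{A_\bullet}(q)\big).
\end{equation}
Here $\Psi_{A_\bullet}$ is a Laurent series with coefficients in the degree completion of $\bA^{\otimes N}$. It is determined universally by the oriented cohomology ring of $X$ and the classes $K$, $L$ and $A_m$.
\end{prop}
\begin{proof}
Expand (\ref{tvir}). Each weight space is a sum of terms of two kinds. The \emph{global} terms, which do not involve the $W_i$, have the form $\pm\pi_!(\cO_{D_i}\otimes M)$. The \emph{local} terms have the form $\pm\pi_!((1-I_iI_j^\vee)\otimes M)$, where either ideal may be $\cO$. In both cases $M$ is a monomial in $L$ and the $\cO(C_m)$. The classes $\mathsf N_m$ are local.

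Let $r_a$ be the rank of the global part of weight $a$. The global terms contribute to $1/e(N^\vir)$ the factor $\prod_{a\ne0}a^{-r_a}$, times a universal series in their Chern characters of positive degree. By (\ref{grr}) these Chern characters are integrals over $X$ of polynomials in $c_1(L)$, $c_i(X)$ and the classes $\ell_m$ of the $C_m$.

To the local terms we apply the recursion of Ellingsrud, G\"ottsche and Lehn \cite[Proposition 3.1]{EGL}. It uses three facts about the universal ideal $I$ on $\cS^{[n-1]}\times_B\cS$. The space $\PP(I)$ maps properly to $\cS^{[n]}$ with degree $n$. The universal ideal of $\cS^{[n]}$ pulls back in $K$-theory to $I-\cO(1)\otimes\cO_\Delta$, where $\Delta$ is the graph of the new point. Finally, the powers of $c_1(\cO(1))$ push forward to the Chern classes of $-I$, up to sign. None of these facts requires compact fibers. All of the maps commute with the projections to $\Sym^nX$ and $B$, so $\theta$ is carried along by the projection formula.

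Removing the points one at a time turns the integral over $H$ in Lemma \ref{nested} into an integral over $\cZ_{A_\bullet}\times_B\cS^n$. The local terms become a universal polynomial in the classes of the diagonals and the pullbacks of $\ell_m$, $c_1(L)$ and $c_i(T_{\cS/B})$. Since $j_y$ is close to $j_0$, these are the restrictions of the corresponding classes on $\cZ_{A_\bullet}\times X^n$. Now apply Lemma \ref{indep}(ii), or the K\"unneth formula in case (b). Integrating over $X^n$ and summing over $n_\bullet$, with the power of $q$ given by (\ref{euler}), defines $\Psi_{A_\bullet}$.
\end{proof}

\section{The universal series}\label{series}

Let $\Psi^0_{A_\bullet}\in\Q((q))$ be the part of $\Psi_{A_\bullet}$ of degree zero.

\begin{lemma}\label{mult}
There are universal nonzero series $w_m,w_{mm'},y_m,v_m\in\Q((q))$ such that
\[ \Psi^0_{A_\bullet}=\prod_mw_m^{A_m^2}\,y_m^{d(A_m)}\,v_m^{(L-K)\cdot A_m}\prod_{m<m'}w_{mm'}^{A_m\cdot A_{m'}} . \]
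\end{lemma}
\begin{proof}
We obtain $\Psi^0$ by replacing each $\ell_m$ by $A_m$. The $r_a$ and the $\chi(\cO_{D_i}\otimes L^{-i})$ are integer linear combinations of the exponents in the statement. So the global factor has the required form.

What remains is a power series with constant term 1, whose coefficients are universal polynomials in the characteristic numbers of $(X,L,A_\bullet)$. For a projective surface with arbitrary line bundles in place of the $\cO(C_m)$, it is the generating series of the integrals over $\prod X^{[n_i]}$ of $\prod c_{n_{m-1}+n_m}(\mathsf N_m)$, divided by the Euler class of the local part of $N^\vir$. The last assertion of Lemma \ref{nested} holds for arbitrary line bundles, since its proof does not use the $s_m$. Hence this series is multiplicative under disjoint unions. As in \cite[Theorem 4.2]{EGL}, its logarithm is then linear in the characteristic numbers. If all $A_m$ vanish the series is 1, because $P$ is empty unless all $n_i=0$. So $c_2$, $K^2$, $K\cdot L$ and $L^2$ do not appear. For the same reason the series do not depend on $N$.
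\end{proof}

\begin{prop}\label{constants}
The series $w_m$, $w_{mm'}$ and $y_1$ are rational. When $-q=e^{iu}$,
\[ w_m=u^{2m}\Big(\frac{(m!)^2}{2^{m-1}}+O(u)\Big),\quad w_{mm'}=\Big(\frac{m'+m}{m'-m}\Big)^2+O(u),\quad y_1=u^{-2}(1+O(u)). \]
\end{prop}
\begin{proof}
Let $A$ be a ruling of $\PP^1\times\PP^1$ and let $L=K$. Then $Z_A(U;q)=y_1$, and there is one sphere through a point. So Proposition \ref{corr} gives the last formula.

Next let $E$ be an exceptional curve in a projective surface. Take $A=rE$ and $L=K-kE$ with $k\ge0$, so that $\kappa=kr$. The invariant $\cD_{aE}$ vanishes for $a\ge2$ because $d(aE)<0$, while $\cD_0(1)=\cD_E(1)=1$. The terms of (\ref{sum}) therefore correspond to partitions $\lambda$ of $r$ into distinct parts:
\begin{equation}\label{exc}
Z_{rE}(1;q)=\sum_\lambda\alpha_\lambda v_\lambda^k,\qquad\alpha_\lambda^{-1}=\prod_{m\in\lambda}w_m\prod_{\substack{m,m'\in\lambda\\m<m'}}w_{mm'},\qquad v_\lambda=\prod_{m\in\lambda}v_m .
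\end{equation}
We will separate these terms by their dependence on $k$.

Let $\mathcal P$ be the space of sequences $g(k)=\sum_{j\ge0}g_j(k)u^j$ in which $g_j$ is a polynomial of degree at most $j/2$. Define the \emph{symbol} of $g$ to be $\sum_na_ns^n$, where $a_n$ is the coefficient of $k^n$ in $g_{2n}$. If $v=1+cu^2+O(u^3)$, then $v^k$ lies in $\mathcal P$ and has symbol $e^{cs}$. Moreover the operator
\[ (\nabla_vg)(k)=u^{-2}\big(g(k+1)-v\,g(k)\big) \]
preserves $\mathcal P$ and acts on symbols as $\partial_s-c$.

Put $\delta=-iu\,e^{iu/2}$. By Proposition \ref{corr}, (\ref{exc}) is rational for each $k$, and
\[ G(k):=u^{2r}\delta^{-kr}Z_{rE}(1;q)=\sum_{n\ge0}u^{2n}\int_{[\overline M_{2r-2n}]^\vir}c_n(-R\pi_*\phi^*L). \]
All of these maps have image in $E$, and $c_1(L|_E)=(k-1)h$, where $h$ is the point class. As $h^2=0$, Riemann--Roch shows that each $\ch_i(-R\pi_*\phi^*L)$ is affine in $k$. For $i=1$ the coefficient of $k$ is $\frac12\pi_*(c_1(\omega_\pi)\phi^*h)$, which is half the stationary descendant $\tau_1(h)$. Hence $G\in\mathcal P$, with symbol $\sum_n\langle\tau_1(h)^n\rangle^\bullet_r\,(s/2)^n/n!$. The descendant invariants of $E$ are those of the spin curve $(\PP^1,\cO(-1))$. By the spin Gromov--Witten/Hurwitz correspondence for $\PP^1$ \cite{GKLS},
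\[ \langle\tau_1(h)^n\rangle^\bullet_r=\sum_\lambda\beta_\lambda(2c_\lambda)^n , \]
where $\lambda$ again runs over partitions of $r$ into distinct parts, and
\[ \beta_\lambda=\prod_{m\in\lambda}\frac{2^{m-1}}{(m!)^2}\prod_{\substack{m,m'\in\lambda\\m<m'}}\Big(\frac{m'-m}{m'+m}\Big)^2,\qquad c_\lambda=-\frac1{24}\sum_{m\in\lambda}m^3 . \]
(We have used Schur's product formula for the dimensions of the spin representations.) So $G$ has symbol $\sum\beta_\lambda e^{c_\lambda s}$.

We claim that $\alpha_\lambda$ and $v_\lambda$ are rational, and that
\[ \tilde\alpha_\lambda:=u^{2r}\alpha_\lambda=\beta_\lambda+O(u),\qquad\tilde v_\lambda:=\delta^{-r}v_\lambda=1+c_\lambda u^2+O(u^3). \]
This will prove the proposition. Use induction on $r$. By the product formulas, the claim about $v_\lambda$ is known if $\lambda$ has at least two parts, and the claim about $\alpha_\lambda$ is known if it has at least three. Subtract the terms with at least three parts from (\ref{exc}) and from $G$, obtaining $G'\in\mathcal P$. The remaining partitions are $(r)$ and those with two parts, and their numbers $c_\lambda$ are distinct.

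Apply $\nabla_{\tilde v_\mu}$ to $G'$ for every $\mu$ with two parts. In (\ref{exc}) this amounts to applying a difference operator with rational coefficients, which leaves $\alpha_{(r)}v_r^k\prod_\mu(v_r-v_\mu)$. The result $g\in\mathcal P$ is thus a geometric progression in $k$, whose symbol is a nonzero multiple of $e^{c_{(r)}s}$. It follows that $v_r$ is rational, with $\tilde v_{(r)}=g(1)/g(0)=1+c_{(r)}u^2+O(u^3)$.

Finally, fix one of the remaining partitions $\lambda$. Apply $\nabla_{\tilde v_\mu}$ to $G'$ for all the others, and set $k=0$. This shows that $\alpha_\lambda$ is rational and that
\[ \tilde\alpha_\lambda\prod_{\mu\ne\lambda}\big(c_\lambda-c_\mu+O(u)\big)=\beta_\lambda\prod_{\mu\neq\lambda}(c_\lambda-c_\mu)+O(u), \]
which completes the induction.
\end{proof}

\section{A review of Taubes' theorems}\label{review}

Let $J$ be a generic tame almost complex structure, and choose all constraints generically. Every exceptional class $E$ is represented by an embedded $J$-sphere, and these are the only irreducible $J$-curves of negative square. Call a class $A$ \emph{good} if $A\cdot E\geq-1$ for all exceptional $E$. Call a $J$-cycle \emph{toral} if all of its components are embedded tori of square zero. Such tori miss the constraints. The following is due to Taubes and McDuff \cite{Taubes,McD}.

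\begin{lemma}\label{shape}
Let $A$ be good. No $J$-cycle in class $A$ meets constraints of total degree greater than $2d(A)$. A cycle which meets constraints of degree $2d(A)$ has disjoint embedded components, and only tori of square zero occur in it with multiplicity greater than 1.
\end{lemma}
\begin{proof}
For a cycle $\sum k_iC_i$ we have $2d(A)=\sum k_i(A\cdot C_i-K\cdot C_i)$. The $i$th term is at least $2d(C_i)$. This follows from goodness if $C_i$ is exceptional, and from $A\cdot C_i\ge k_iC_i^2\geq C_i^2$ otherwise. Also $d(C_i)\ge\ind C_i$, with equality only if $C_i$ is embedded. This proves the first statement. If equality holds throughout, a non-exceptional $C_i$ misses the other components and has $(k_i-1)C_i^2=(k_i-1)d(C_i)=0$. An exceptional $C_i$ has $k_i=1+\sum_{j\neq i}k_jC_i\cdot C_j$. So no two exceptional components meet, and they have multiplicity 1.
\end{proof}

Taubes assigns a weight to each multiple of each embedded torus of square zero. Let $p(A)$ be the sum, over toral cycles in class $A$, of the products of these weights. For a monomial $x$, let $\mathcal C(x)$ be the set of embedded, possibly disconnected $J$-curves of index $\frac12\deg x$ which meet the constraints and contain no torus of square zero. Each has a sign. We fix the conventions for odd classes in $SW$ so that Taubes' sign is the one used in Gromov--Witten theory. We need the following facts.

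\begin{itemize}
\item[(T1)] If $A$ is good and $\deg x=2d(A)$, then \cite{Taubes}
\[ SW_A(x)=\sum_{C\in\mathcal C(x)}\sgn(C)\,p(A-[C]). \]
\item[(T2)] If $E$ is exceptional and $A\cdot E=-k\le-2$, then $SW_A(x)=SW_{A-E}(U^{k-1}x)$. This is part of the blowup formula, which determines the invariants of a blowup of $X$ from those of $X$ \cite{FS,LL}.
\item[(T3)] If $SW_A(x)\ne0$, some $J$-cycle in class $A$ meets the constraints of $x$. If $b^+>1$, then $SW_A=0$ unless $d(A)=0$ \cite{Taubes}.
\item[(T4)] By \cite[Theorem 4.5]{IP},
\[ \prod_{m\geq1}\Big(\sum_Ap(A)T^{mA}\Big)=\exp\Big(\sum_{A^2=K\cdot A=0}GW_A(1)\,T^A\Big). \]
\end{itemize}

Let $A$ be good and let $\deg x=2d(A)$. By Lemma \ref{shape}, the maps counted by $GW_A^\bullet(x)$ are the unions of an element of $\mathcal C(x)$ with covers of tori of square zero. So (T4) gives
\begin{equation}\label{embedded}
GW^\bullet_A(x)=\sum_{\sum mA_m=A}\Big(\sum_{C\in\mathcal C(x)}\sgn(C)\,p(A_1-[C])\Big)\prod_{m\ge2}p(A_m).
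\end{equation}

\section{Proofs of Theorems \ref{main} and \ref{closed}}\label{proofs}

\begin{prop}\label{dsw}
Let $X$ be $\Lambda$-admissible. For all sufficiently small $\ep$, we have $\cD_A=SW_A$ whenever $\omega\cdot A\le\Lambda$.
\end{prop}
\begin{proof}
We use induction on $\omega\cdot A$. If $A\neq0$ has nonpositive area both sides vanish, and the case $A=0$ is trivial. Let $x$ be a monomial of degree $2d(A)$.

Suppose first that $A\cdot E=-k\le-2$ for an exceptional class $E$. The fibers contain no spheres, so by regularity $E$ is represented by an embedded $j_0$-sphere. This is its only stable representative of genus zero. If $\omega\cdot E\ge\omega\cdot A$, there is no $j_0$-cycle in class $A$, and both sides vanish. Otherwise, Gromov compactness shows that $E$ is represented by an embedded sphere for each structure within $\ep$ of $j_0$. By positivity of intersections, every divisor in $\cZ_A$ contains such a sphere.

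Since $H^*(\cO_E(E))=0$ and $H^0(\cO_E(D))=0$, addition is an isomorphism $\cZ_{A-E}\times_B\cZ_E\to\cZ_A$. The exact sequence
\[ 0\to\cO_{D-E}(D-E)\to\cO_D(D)\to\cO_E(D)\to0 \]
shows that the virtual tangent bundles differ by the bundle $R^1\pi_*\cO_E(D)$, of rank $k-1$. By Lemma \ref{virtual}(ii), applied to the zero section, the virtual classes differ by its Euler class. By Lemma \ref{indep}(ii), we may discard classes of positive degree from $\cZ_E$. Then (\ref{grr}) gives the bundle the Chern character $(k-1)e^U$. Hence $\cD_A(x)=\cD_{A-E}(U^{k-1}x)\,\cD_E(1)$, which is $SW_A(x)$ by induction and (T2).

Now suppose that $A$ is good. We compare (\ref{sum}) with (\ref{embedded}), term by term. The sequence $(A,0,\ldots)$ contributes $\cD_A(x)\Psi^0$ to the first, where $\Psi^0=w_1^{A^2}y_1^{d(A)}$, and $SW_A(x)$ to the second. In every other term of (\ref{sum}) we may replace $\cD$ by $SW$, by induction.

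Suppose that some other sequence $A_\bullet$ contributes to one of the two sums. By (T3), or directly in the case of (\ref{embedded}), there are $J$-cycles $C_m$ in the classes $A_m$ which together meet the constraints of $x$. If a part of $\Psi_{A_\bullet}$ of positive degree contributed, they would meet further constraints as well. Lemma \ref{shape}, applied to $\sum mC_m$, rules this out. It also shows that $C_m$ is toral for $m\geq2$, so that $C_1$ carries all of the constraints. We may now replace any $C_m$ with $m\ge2$ by another $J$-cycle in the same class and apply the lemma again. So \emph{every} $J$-cycle in class $A_m$ is toral for $m\ge2$.

The description in Lemma \ref{shape} shows that all $A_m$ are good, and that $A_m\cdot A_{m'}=K\cdot A_m=0$ for $m\geq2$ and all $m'$. Therefore $\Psi^0_{A_\bullet}=\Psi^0$. By (T1), $SW_{A_m}(1)=p(A_m)$ for $m\geq2$, and the bracket in (\ref{embedded}) is $SW_{A_1}(x)$. Thus the term of (\ref{sum}) is $\Psi^0$ times the term of (\ref{embedded}). Adding up,
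\[ Z_A(x;q)=\Psi^0\cdot\big(\cD_A(x)-SW_A(x)+GW^\bullet_A(x)\big). \]
By Proposition \ref{constants}, $\Psi^0=u^{2K\cdot A+\deg x}(1+O(u))$. Comparison with (\ref{lead}) gives $\cD_A(x)=SW_A(x)$.
\end{proof}

Combining Propositions \ref{corr}, \ref{universal} and \ref{dsw}, with $L=K$, we obtain the general formula.

\begin{thm}\label{formula}
Let $X$ be $\Lambda$-admissible, let $\omega\cdot A\le\Lambda$, and let $x\in\bA$ be homogeneous of even degree. Then
\[ \sum_{\sum mA_m=A}(SW_{A_1}\otimes\cdots\otimes SW_{A_N})\big(\hat x\,\Psi_{A_\bullet}(q)\big) \]
is a rational function of $q$. Its expansion under $-q=e^{iu}$ is
\[ u^{2K\cdot A+\deg x}\big(GW^\bullet_A(x)+O(u)\big). \]
\end{thm}

To pass to an arbitrary $X$, we use deformation invariance and the fact that the connected invariants $GW_A(x)$ of a 4-manifold are unchanged when $A$ is pulled back to a blowup \cite{Hu}.

\begin{proof}[Proof of Theorem \ref{main}]
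Identify the two cohomology rings. We may assume that $[\omega_1]$ is rational. The quadric $\{a\in H^2(X_2;\R):a^2=[\omega_1]^2\}$ has a rational point, so its rational points are dense. After perturbing and scaling, we may therefore assume that $[\omega_1]$ and $[\omega_2]$ are integral and have the same square. Pencils of the same degree $k$ on $X_1$ and $X_2$ then have the same number of base points. The blowups $X_1'$ and $X_2'$ again have the same cohomology ring, canonical class and Seiberg--Witten invariants.

Fix $A\in H^2(X_1;\Z)$. Let $S_i$ be the monoid generated by the classes of $X_i'$ with a nonzero connected invariant. Let $\Pi$ be the finite set of classes $A'$ such that, for $i=1$ or $i=2$, both $A'$ and $A-A'$ lie in $S_i$. On both blowups, $GW_A$ is given by the same polynomial in the invariants $GW^\bullet_{A'}$ with $A'\in\Pi$.

Fix a tame structure $J_i$ on $X_i$ which is integrable on a ball. Up to deformation, $X_i'$ is a blowup at points of this ball. So the images in $X_i$ of the classes in $S_i$ are represented by $J_i$-cycles. The images of the classes in $\Pi$ thus lie in a finite set which does not depend on $k$. Choose $\Lambda$ larger than the areas of all classes in this set, for both forms. Then choose $k$ large and the exceptional spheres small. Both blowups are now $\Lambda$-admissible, and all classes in $\Pi$ have area at most $\Lambda$ in both. Theorem \ref{formula} completes the proof.
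\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
Let $X'$ be a $\Lambda$-admissible blowup of $X$, and consider classes of area at most $\Lambda$ in $X'$. By (T3), each $SW_{A_m}$ vanishes in positive degree. So Theorem \ref{formula} gives $GW_A^\bullet(x)=0$ for $\deg x>0$, and the same follows for the connected invariants.

For $x=1$, only sequences with all $d(A_m)=0$ contribute. By Lemma \ref{mult} the rational function in Theorem \ref{formula} is
\[ \sum_{\sum mA_m=A}\ \prod_mSW_{A_m}(1)\,w_m^{A_m^2}\prod_{m<m'}w_{mm'}^{A_m\cdot A_{m'}} . \]
Here $\sum2mA_m^2=2K\cdot A$. Proposition \ref{constants} therefore gives (\ref{closedform}) for $X'$, up to area $\Lambda$.

The classes with nonzero Seiberg--Witten invariant on $X'$ are obtained from those of $X$ by adding any sum of distinct exceptional classes of the blowup, and the invariant is unchanged. So the right side of (\ref{closedform}) for $X'$ is the product of the right side for $X$ with a series in the exceptional classes alone. Take logarithms and keep the classes pulled back from $X$. Since $\Lambda$ is arbitrary, the theorem follows.
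\end{proof}

\section{Two uses of Stein neighborhoods}\label{tech}

\subsection{Integrable structures near a moving finite set}

\begin{lemma}\label{local}
Let $t\notin V$ and $\Sigma=\Sigma_t$. Let $G\subset\R^\nu\times\Sigma$ be a compact set whose fibers $G_a$, for $a\in\R^\nu$, are finite. Then there is a holomorphic family $\cS\subset\C^\nu\times X$ containing $G$.
\end{lemma}
\begin{proof}
We first construct a smooth function $\psi$ on $\R^\nu\times\Sigma$ which is negative on $G$, positive outside a compact set $W$, and strictly subharmonic along $\Sigma$ on $W$. Let $\Delta$ be the Laplacian of a conformal metric on $\Sigma$. Note that for $a'$ near $a$, the set $G_{a'}$ lies in any given neighborhood of $G_a$. So a partition of unity on $\R^\nu$ gives a function $\varphi$ with $\Delta\varphi>1$ on $G$ and $|\varphi|\le c_0$ for some $c_0$. For some $\eta>0$ we have $\Delta\varphi>1$ on the closed $2\eta$-neighborhood $W$ of $G$.

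Average the Green's functions with poles at the points of $G_a$ and smooth the result. This gives a function $\psi_a$ on $\Sigma$ with $\Delta\psi_a\ge-1$, such that $\psi_a\geq-c_1$ outside the $\eta$-neighborhood of $G_a$ and $\psi_a<-c_1-2c_0-1$ on $G_a$. The constant $c_1\ge0$ depends only on $\eta$. Put $\psi_a=0$ if $G_a$ is empty. For a sufficiently fine partition of unity $\{\chi_a\}$ on $\R^\nu$, the function $\psi=\sum\chi_a\psi_a+\varphi+c_0+c_1+1$ has the required properties.

Let $\mathcal C$ be a Kuranishi family for $\Sigma$, over a ball with coordinates $\tau$. Near $\Sigma$, the fibration $f$ with its fiberwise complex structure is the pullback of $\mathcal C$ by a smooth map. Extend $\psi$ using a smooth trivialization of $\mathcal C$, and consider the function
\[ \psi(\operatorname{Re}y,\cdot)+c\,(|\operatorname{Im}y|^2+|\tau|^2) \]
on $\C^\nu\times\mathcal C$. For large $c$, the set $\Omega$ where it is negative is relatively compact, and the function is strictly plurisubharmonic near $\overline\Omega$. So $\Omega$ is a Stein neighborhood of $G$.

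By Cartan's Theorem B, the vector fields $\partial/\partial\tau_i$ lift to holomorphic vector fields on $\Omega$ which annihilate $y$. Their flows give a holomorphic retraction onto $\Omega_0=\Omega\cap\{\tau=0\}$, defined near $G$ and preserving $y$. We thus obtain maps $R_y$ from open subsets of $X$ to $\Sigma$, which restrict to the identity on $\Sigma$ and are holomorphic in $y$ and along the fibers. Let $j'_y$ be the pullback of the product structure on $S^2\times\Sigma$ by $(f,R_y)$. It has the form (\ref{b}) with $b=-\partial_{\bar z}R_y/\partial_wR_y$, which is holomorphic in $(y,w)$.

It remains to make this family close to $j_0$. Along $G$, the difference $j'_y-j_0$ is $d\bar z\otimes\beta$ for a continuous section $\beta$ of $T\Sigma$. Since $\Omega_0$ is Stein, for each $a$ there is a holomorphic section $\beta_a$ of $T\Sigma$ on $\Omega_0$ which agrees with $\beta$ on the finite set $\{a\}\times G_a$. A sufficiently fine finite partition of unity gives a uniform approximation $\sum\chi_a\beta_a$ to $\beta$ on $G$. Replace the $\chi_a$ by approximating polynomials in $y$. This gives a holomorphic section $\beta'$ as close to $\beta$ on $G$ as we wish. Then $j_y=j'_y-d\bar z\otimes R_y^*\beta'$ is a holomorphic family on a small neighborhood of $G$.
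\end{proof}

\subsection{Virtual classes of complex spaces}
The usual proofs of virtual localization \cite{GP} and of Siebert's formula \cite{Siebert} use a global embedding in a smooth space. For compactly supported integrals one can always arrange this, by an analytic form of the Jouanolou trick used in \cite{GT}. Below, $\Gamma$ is trivial or is the product of a circle and a finite group.

\begin{lemma}\label{stein}
Let $M$ be a complex space with a $\Gamma$-equivariant perfect obstruction theory, and let $\Theta$ be an equivariant class supported on a compact invariant set $G$. There are a representation $V$, an equivariant smooth map $g\co M\to V$, and an invariant Stein open set $M'\subset M\times V$ which contains the graph of $g|_G$. If $\Theta'$ is the product of $\Theta$ with the pullback of the Thom class of $V$ under $v-g$, then $\int_{[M]^\vir}\Theta=\int_{[M']^\vir}\Theta'$.
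\end{lemma}
\begin{proof}
Let $G'$ be a compact invariant neighborhood of $G$. Choose finitely many local holomorphic embeddings $\zeta_a$ of $M$ in affine spaces, and cutoff functions $\chi_a$ supported in their domains with no common zero on $G'$. The antiholomorphic derivative of $g=(\chi_a,\chi_a\bar\zeta_a)_a$ is injective on the Zariski tangent spaces along $G'$. We can make $g$ equivariant, keeping this property, by approximating its components with finite Fourier sums and including a basis for the span of their translates.

The function $|v-g|^2$ is then strictly plurisubharmonic near the graph of $g|_{G'}$. Let $\psi$ be an invariant smooth function on $M$ which is negative on $G$ and positive outside $G'$. For large $c$, the function $\psi+c|v-g|^2$ is strictly plurisubharmonic near the compact set where it is nonpositive. So the set $M'$ where it is negative is Stein. The last statement is integration over $V$.
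\end{proof}

\begin{lemma}\label{virtual}
For compactly supported integrands, the following hold.
\begin{itemize}
\item[(i)] The virtual localization formula is valid for circle actions on complex spaces, and on their quotients by finite groups commuting with the action.
\item[(ii)] Let $P\subset M$ be the zero scheme of a section of a vector bundle $\mathsf N$. Suppose that $P$ and $M$ have perfect obstruction theories with $T^\vir_P=T_M^\vir-\mathsf N$ in topological $K$-theory. Then $\int_{[P]^\vir}\Theta=\int_{[M]^\vir}\Theta\,e(\mathsf N)$.
\end{itemize}
\end{lemma}
\begin{proof}
Replace $M$ by the space $M'$ of Lemma \ref{stein}, and shrink it slightly. This changes neither side of either formula; in (i), the Euler class of the moving part of $V$ cancels. Now $M$ embeds equivariantly as a closed subspace of a Stein manifold $W$, with ideal $I$. By Theorems A and B, its obstruction theory is represented by a complex $E^\vee\to\Omega_W|_M$, with a surjection $E^\vee\to I/I^2$. After shrinking $W$, we can extend the bundle $E$ to $W$ and lift this surjection to $I$, equivariantly by averaging. So $M$ is the zero scheme of a holomorphic section of $E$, and $[M]^\vir$ is the localized Euler class of that section.

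Statement (i) is now the Atiyah--Bott formula on $W$. The localized Euler class is the part of the expected dimension of $c(E)\cap s(M,W)$. This equals
\[ c(T^\vir_M)^{-1}\cap\big(c(T_W)\cap s(M,W)\big), \]
and the class in parentheses is independent of the embedding \cite{Siebert}. Hence a virtual class depends only on the complex space and the $K$-theory class of its virtual tangent bundle. In (ii) we may therefore present $P$ as the zero scheme of a section of $E\oplus\mathsf N$, and the formula follows.
\end{proof}

\end{document}
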